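\documentclass[reqno]{amsart}
\usepackage[left=3cm,right=3cm,bottom=3.5cm]{geometry}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Sharp asymptotics in generalized sign Fourier uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B10, 52C17}
\keywords{Fourier transform, sign uncertainty, Mellin transform, Airy function, sphere packing.}

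\begin{document}

\begin{abstract}
We study the weighted sign uncertainty principle of Carneiro and Quesada-Herrera. For the weights $|x|^\gamma$ on $\R^d$ we decide, for all $d$ and $\gamma$, whether the principle holds, and we find the optimal constant asymptotically, uniformly in both parameters. Away from $\gamma=-d/2$ we also find the second term, which is governed by the first zero $a_1$ of the Airy function. In particular, both classical sign uncertainty constants and the Cohn--Elkies radius equal $\sqrt d/\pi+(|a_1|(6\pi)^{-1/3}+o(1))\,d^{-1/6}$. Finally, we prove the principle for all even or odd polynomial weights, and the dimension shift identity for all harmonic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We use the normalization $\widehat f(\xi)=\int_{\R^d}f(x)e^{-2\pi i x\cdot\xi}\dd x$. A Fourier eigenfunction with non-positive integral cannot be non-negative outside a very small ball. This was discovered by Bourgain, Clozel and Kahane \cite{BCK} for the eigenvalue $+1$, and by Cohn and Gon\c{c}alves \cite{CG} for the eigenvalue $-1$. Carneiro and Quesada-Herrera \cite{CQ} introduced a weight into the problem, as follows.

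Let $P:\R^d\to\R$ be locally integrable, with $P(-x)=(-1)^{\rr}P(x)$ for some $\rr\in\{0,1\}$, and let $s\in\{+1,-1\}$. For a real function $F$ put $r(F)=\inf\{r>0: F(x)\ge0\text{ for all }|x|\ge r\}$, where $\inf\emptyset=\infty$. Define
\[
\mathcal A_s(P;d)=\left\{
\begin{array}{l}
f\in L^1(\R^d)\setminus\{\mathbf 0\}\text{ continuous and real-valued, with }\widehat f=si^{\rr}f;\\[2pt]
Pf\in L^1(\R^d),\quad \int_{\R^d}Pf\le0,\quad r(Pf)<\infty
\end{array}\right\}
\]
and
\[
\A_s(P;d)=\inf_{f\in\mathcal A_s(P;d)}r(Pf).
\]
These objects carry an asterisk in \cite{CQ}. For the homogeneous weights considered below, the infimum is the same as in the formulation with a pair $f,\widehat f$; see \cite[\S1.2]{CQ}. The \emph{sign uncertainty principle} for $P$ is the assertion that $\A_s(P;d)>0$. The classical constants are $\A_s(d)=\A_s(\mathbf 1;d)$, and the known exact values are
\begin{equation}\label{exact}
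\A_{-1}(1)=1,\qquad \A_{-1}(8)=\A_{+1}(12)=\sqrt2,\qquad \A_{-1}(24)=2;
\end{equation}
see \cite{CE,CG,CKMRV,Vi}.

A weight is called \emph{admissible} in \cite{CQ} if $\|f\|_q\le C\|Pf\|_1$ for some $q$ and all integrable $f$ with $\widehat f=\pm i^\rr f$, together with a local condition on $P$.

\begin{theoremA}[Carneiro and Quesada-Herrera \cite{CQ}]\leavevmode
\begin{itemize}
\item[(i)] The sign uncertainty principle holds for admissible weights.
\item[(ii)] For $\gamma>-d$ one has $\A_s(|x|^\gamma;d)\le\sqrt{\max\{d+\gamma,-\gamma\}/2\pi}+O(1)$. If $s=-1$ and $\gamma\le-d/2$, then $\A_s(|x|^\gamma;d)=0$. In the other cases $\A_s(|x|^\gamma;d)>0$, provided that $|\gamma+d/2|\ge\eps(d)$ for a certain $\eps(d)\in\{\frac12,1,\frac32\}$.
\end{itemize}
\end{theoremA}

The range $|\gamma+d/2|<\eps(d)$ was left open. An example of Nazarov \cite[\S6]{CQ} shows that the natural admissibility inequalities fail for negative powers in dimension one. Moreover, the lower bounds of \cite{CQ} do not match the upper bound even in order of magnitude, either when $\gamma$ is near $-d/2$ or when $\gamma$ is much larger than $d$.

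The unweighted problem is closely related to sphere packing. Let $\A_{LP}(d)$ be the infimum of $r(-F)$ over the continuous, even, real-valued $F$ with $F,\widehat F\in L^1(\R^d)$, $\widehat F\ge0$ and $F(0)=\widehat F(0)=1$. Cohn and Elkies \cite{CE} proved that sphere packings in $\R^d$ have density at most $\A_{LP}(d)^d\,|B_{1/2}|$. By considering $\widehat F-F$ one sees that $\A_{-1}(d)\le\A_{LP}(d)$ \cite{CG}. The following result, conjectured in \cite{ACHLT}, was proved in 2026.

\begin{theoremB}[OpenAI {\cite[Chapter 1]{OAI}}]
As $d\to\infty$, each of $\A_{+1}(d)$, $\A_{-1}(d)$ and $\A_{LP}(d)$ equals $\big(\frac1\pi+o(1)\big)\sqrt d$.
\end{theoremB}

No rate of convergence is given there. Related recent work includes the explicit bound $\A_{+1}(d)\le\sqrt{2\lfloor d/16\rfloor+2}$ of Lee \cite{Lee} for $4\mid d$, and the $L^2$--$L^1$ inequalities of Edwin \cite{Ed}.

\subsection{Power weights}
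For $\gamma>-d$ write
\[
\lambda=\tfrac d2,\qquad \sigma=|\gamma+\lambda|,\qquad n=\lambda+\sigma=\max\{d+\gamma,-\gamma\},\qquad\theta=\frac\sigma n\in[0,1),
\]
and define
\[
R(d,\gamma)=\sqrt{\frac{2\sigma}{\pi}}\;\frac{\Gamma\big(\frac n{4\sigma}+\frac12\big)}{\Gamma\big(\frac n{4\sigma}\big)}\,.
\]
At $\sigma=0$ this is understood as the limit $\sqrt{d/4\pi}$. Our first result covers every case in which Theorem A does not give the value zero.

\begin{theorem}[The whole range]\label{T1}
There is a universal constant $C$ with the following property. Let $d\ge1$, and let either $s=+1$ and $\gamma>-d$, or $s=-1$ and $\gamma>-d/2$. Then
\[
e^{-Cn^{-2/3}}\,R(d,\gamma)\ \le\ \A_s(|x|^\gamma;d)\ \le\ e^{Cn^{-2/3}}\,R(d,\gamma).
\]
In particular, the sign uncertainty principle for $|x|^\gamma$ fails if and only if $s=-1$ and $\gamma\le-d/2$.
\end{theorem}

\noindent{\sc Remark:} Since $R(d,0)=\sqrt d/\pi$, this contains the statement of Theorem B on $\A_{\pm1}(d)$, with a rate. For fixed $d$ and $\gamma\to\infty$ it gives $\A_s(|x|^\gamma;d)\sim\frac{\Gamma(3/4)}{\Gamma(1/4)}\sqrt{2\gamma/\pi}$. As $\gamma$ increases through $-d/2$, the constant $\A_{-1}(|x|^\gamma;d)$ jumps from $0$ to about $\sqrt{d/4\pi}$.

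\smallskip

The exponent $2/3$ is optimal, and we can identify the next term. Let $0>a_1>a_2>\cdots$ be the zeros of the Airy function $\Ai$, so that $a_1=-2.338\ldots$, and put
\[
\kappa(\theta)=\int_0^\infty te^{-t}(1+\tanh\theta t)\dd t .
\]

\begin{theorem}[The second term]\label{T2}
Let $d,\gamma,s$ be as in Theorem \ref{T1}. As $\sigma/n^{2/3}\to\infty$,
\[
\A_s(|x|^\gamma;d)=R(d,\gamma)\left(1+\frac{|a_1|\,\kappa(\theta)^{1/3}+o(1)}{n^{2/3}}\right).
\]
\end{theorem}

For $\gamma=0$ we have $n=d$, $\theta=\frac12$ and $\kappa(\frac12)=\pi^2/6$. The resulting expansion also holds for the linear programming bound.

\begin{theorem}[The classical constants]\label{T3}
As $d\to\infty$, each of $\A_{+1}(d)$, $\A_{-1}(d)$ and $\A_{LP}(d)$ equals
\[
\frac{\sqrt d}{\pi}+\frac{|a_1|}{(6\pi)^{1/3}}\,d^{-1/6}+o(d^{-1/6}).
\]
Consequently, the optimal Cohn--Elkies bound for the packing density is
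\[
\A_{LP}(d)^d\,|B_{1/2}|=\Big(\frac e{2\pi}\Big)^{d/2}\exp\Big(\big(|a_1|(\pi^2/6)^{1/3}+o(1)\big)\,d^{1/3}\Big).
\]
\end{theorem}

The two constants are approximately $0.8785$ and $2.76$.

\subsection{Polynomial weights and dimension shifts}
For polynomial weights, the admissibility hypothesis in Theorem A (i) can be dropped.

\begin{theorem}[Polynomial weights]\label{T4}
If $P$ is a non-zero real polynomial that is even or odd, then $\A_s(P;d)>0$ for both signs $s$.
\end{theorem}

The next identity is proved in \cite[Theorem 4]{CQ} when $H$ is $x_1x_2\cdots x_\ell$ composed with an orthogonal map. For other $H$, only the inequality $\le$ is obtained there.

\begin{theorem}[Dimension shifts]\label{T5}
Let $H$ be any non-zero homogeneous harmonic polynomial of degree $\ell$ on $\R^d$, and let $s'=s(-1)^{\lceil\ell/2\rceil}$. Suppose that $P(y)=P_0(|y|)$ is locally integrable on $\R^{d+2\ell}$, with $|P|$ bounded below by a positive constant outside a ball, and that $\widetilde P(x)=H(x)P_0(|x|)$ is locally integrable on $\R^d$. Then
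\[
\A_{s'}(\widetilde P;d)=\A_s(P;d+2\ell).
\]
\end{theorem}

Thus Theorems \ref{T1} and \ref{T2} carry over to the weights $H(x)|x|^\gamma$ with $\gamma\ge0$. From \eqref{exact} we also get new exact values.

\begin{corollary}[Sharp constants]
For $H$ and $s'$ as above, $\A_{s'}(H;d)=\sqrt2$ if $(s,d+2\ell)$ is $(-1,8)$ or $(+1,12)$, and $\A_{s'}(H;d)=2$ if $(s,d+2\ell)=(-1,24)$. For example, $\A_{-1}(\re(x_1+ix_2)^\ell;2)$ equals $\sqrt2,\sqrt2,2$ for $\ell=3,5,11$, respectively.
\end{corollary}

\noindent{\sc Remark:} We do not determine the second term when $\sigma=O(n^{2/3})$, nor the true size of the error in Theorem \ref{T3}. Theorem \ref{T4} does not assert that the class $\mathcal A_s(P;d)$ is non-empty.

\subsection{Methods}
Three ideas come from \cite[Chapter 1]{OAI}: the maximum principle for the Mellin transform in a strip; the multiplication of the Mellin transform of a Gaussian by an even factor $\exp\int(\cosh za-1)w(a)\dd a$; and the use of real saddle points to prove positivity. Our factor $E$ in \S\ref{Sec2} is an exact, weighted version of the limiting factor in that work.

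We use $E$ for both the lower and the upper bounds. It turns the Fourier transform into a reflection, at the cost of a convolution whose kernel tends to the Airy function at the scale $n^{-2/3}$. The limiting extremal problem is solved exactly by a Gauss-type quadrature formula. Quadrature formulas, with extremizers given by a square divided by a simple factor, are familiar from sign problems for bandlimited functions \cite{CIR,GIT}. Near $\gamma=-d/2$, and for polynomial weights, we instead construct summation formulas with non-negative weights, which play the role of the Poisson-type formulas in \cite{CE,CG}.

\subsection{Notation}
The open ball of radius $r$ about the origin is $B_r$, and $\Sch$ is the Schwartz space. We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if both $A\lesssim B$ and $B\lesssim A$. For a function or measure $h$ on $\R$ we put $\Lap h(\zeta)=\int_\R h(y)e^{\zeta y}\dd y$. We use freely that a compactly supported Fourier eigenfunction is zero. Standard facts on Gamma, Airy and Bessel functions are in \cite[Chapters 5, 9, 10]{DLMF}.

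\section{Preliminaries on the Mellin transform}\label{Sec2}

\subsection{Reductions}
For radial weights $|x|^\gamma$ it suffices to consider radial functions, by averaging over rotations \cite[\S5.1]{CQ}. For radial $f$ set
\[
g(u)=e^{\lambda u}f(e^u),\qquad M_f(z)=\Lap g(z)=\frac1{|\mathbb S^{d-1}|}\int_{\R^d}f(x)|x|^{z-\lambda}\dd x .
\]
Note that $f\in L^2(\R^d)$ if and only if $g\in L^2(\R)$. With $G(z)=\pi^{-z/2}\,\Gamma\big(\frac{\lambda+z}2\big)$, we have the classical functional equation
\begin{equation}\label{FE}
\frac{M_{\widehat f}(z)}{G(z)}=\frac{M_f(-z)}{G(-z)}.
\end{equation}
It holds for $|\re z|<\lambda$ if $f,\widehat f\in L^1$ (cf.\ \cite[Chapter V, \S1]{St}), and hence a.e.\ on $\re z=0$ if $f\in L^2$.

If $s=+1$ and $-d<\gamma<0$, then \eqref{FE} shows that the problem is unchanged by $\gamma\mapsto-d-\gamma$, as observed in \cite[\S6.3]{CQ}. So, through \S\ref{SecLP}, we assume that
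\[
\sigma=\lambda+\gamma\ge0,\qquad\text{with }\sigma>0\text{ if }s=-1.
\]
The integral condition on $f$ is then $M_f(\sigma)\le0$.

\subsection{An even multiplier}
Define
\[
E(z)=\frac1{G(\sigma)}\exp\left(-\int_0^\infty\Big(\frac{\cosh za}{\cosh\sigma a}-1\Big)\frac{e^{-na}}{a(1-e^{-2a})}\dd a\right),\qquad W=GE.
\]
The function $E$ is even, holomorphic and zero-free for $|\re z|<n+\sigma$. Put
\begin{gather*}
m(a)=\frac{(1+\tanh\sigma a)\,e^{-na}}{a(1-e^{-2a})},\qquad
\Psi(\zeta)=\int_0^\infty(\sinh\zeta a-\zeta a)\,m(a)\dd a\quad(|\re\zeta|<n),\\
u_*=\frac{\Gamma'(n/2)}{2\,\Gamma(n/2)}-\frac{\log\pi}2-\int_0^\infty\frac{e^{-na}\tanh\sigma a}{1-e^{-2a}}\dd a,\qquad
\beta^3=\frac12\int_0^\infty a^3m(a)\dd a,
\end{gather*}
and
\[
b=\beta\sigma,\qquad K(\zeta)=e^{-\Psi(\zeta/\beta)}.
\]
Since $0\le(1-e^{-2a})^{-1}-(2a)^{-1}\le1$, we have
\begin{equation}\label{mb}
\frac{e^{-na}}{2a^2}\le m(a)\le\frac{(1+2a)\,e^{-na}}{a^2}.
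\end{equation}
The function $\Psi$ is odd. For $0\le\eta<n$ and real $t$,
\begin{equation}\label{D}
\Psi(\eta)-\re\Psi(\eta+it)=D_\eta(t):=\int_0^\infty\sinh(\eta a)(1-\cos ta)\,m(a)\dd a\ \ge\ \frac\eta4\log\Big(1+\frac{t^2}{n^2}\Big).
\end{equation}
Here we used \eqref{mb}, $\sinh\eta a\ge\eta a$, and $\int_0^\infty(1-\cos ta)e^{-na}\frac{\mathrm da}a=\frac12\log(1+t^2/n^2)$.

\begin{lemma}\label{LK}
The following hold, with constants independent of $d$ and $\gamma$.
\begin{itemize}
\item[(i)] $W(\sigma+\zeta)=\exp(u_*\zeta-\Psi(\zeta))$ for $|\re\zeta|<n$.
\item[(ii)] $u_*=\log R(d,\gamma)+O(1/n)$, $\ \beta\simeq n^{-2/3}$, and $4\beta^3=\kappa(\theta)n^{-2}+O(n^{-3})$. If $\theta\le\frac12$, then $\log R(d,\gamma)=\frac12\log\frac\lambda{2\pi}+O(\theta^2)$.
\item[(iii)] For real $\tau$ we have $|K(i\tau)|=1$ and $|\partial_\tau^jK(i\tau)|\le C_j(1+|\tau|)^{2j}$. As $n\to\infty$, $\Psi(\zeta/\beta)\to\zeta^3/3$ locally uniformly in $\mathbb C$.
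\item[(iv)] There is $n_0$ such that, for $n\ge n_0$, we have $4\le1/\beta\le n/2$ and $|K(-1+i\tau)|\lesssim(1+\tau^2)^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Malmst\'en's formula for $\log\Gamma$ gives
\[
\log\frac{G(\sigma+\zeta)}{G(\sigma)}=\Big(\frac{\Gamma'(n/2)}{2\,\Gamma(n/2)}-\frac{\log\pi}2\Big)\zeta+\int_0^\infty\frac{(e^{-\zeta a}-1+\zeta a)\,e^{-na}}{a(1-e^{-2a})}\dd a .
\]
Combine this with $\cosh((\sigma+\zeta)a)/\cosh\sigma a=\cosh\zeta a+\tanh\sigma a\,\sinh\zeta a$.

(ii) Replace $(1-e^{-2a})^{-1}$ by $(2a)^{-1}+O(1)$ and recall that $n\ge\frac12$. This and \eqref{mb} give the claims on $\beta$, and also $u_*=\frac12\log\frac n{2\pi}-\frac12I(\theta)+O(1/n)$, where
\[
I(\theta)=\int_0^\infty e^{-t}\tanh(\theta t)\,\frac{\mathrm dt}t=\log\frac1{4\theta}+2\log\frac{\Gamma(\frac1{4\theta})}{\Gamma(\frac1{4\theta}+\frac12)}.
\]
To check this classical evaluation, differentiate in $v=1/\theta$, use
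\[
\int_0^\infty e^{-vt}\tanh t\dd t=\frac12\Big(\frac{\Gamma'}\Gamma\big(\tfrac v4+\tfrac12\big)-\frac{\Gamma'}\Gamma\big(\tfrac v4\big)\Big)-\frac1v,
\]
and let $v\to\infty$. Hence $R(d,\gamma)^2=\frac n{2\pi}e^{-I(\theta)}$. The last claim follows from $n=\lambda/(1-\theta)$ and $I(\theta)=\theta+O(\theta^3)$.

(iii) The function $\Psi(i\tau/\beta)$ is purely imaginary and is $O(\tau^3)$ at the origin. By \eqref{mb}, its derivative of order $j\ge3$ is at most $\beta^{-j}\int a^jm\le C_jn^{1-j/3}$ in modulus. This gives the first two claims. For $|\zeta|\le\beta n/2$, Taylor's formula and \eqref{mb} give $|\Psi(\zeta/\beta)-\zeta^3/3|\lesssim|\zeta|^5\beta^{-5}n^{-4}\simeq|\zeta|^5n^{-2/3}$.

(iv) For large $n$, by \eqref{D}, part (iii) and Bernoulli's inequality,
\[
|K(-1+i\tau)|\le e^{\Psi(1/\beta)}\Big(1+\frac{\tau^2}{\beta^2n^2}\Big)^{-1/(4\beta)}\lesssim\Big(1+\frac{\tau^2}{4\beta^3n^2}\Big)^{-1}.\qedhere
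\]
\end{proof}

\subsection{Profiles}
The \emph{profile} of a radial function $f$ is
\[
h(y)=\beta\,e^{\sigma u}g(u),\qquad\text{where }u=u_*+\beta y .
\]
Thus $h(y)$ has the sign of $f$ at the radius $e^{u_*+\beta y}$, and $\int_{\R^d}|x|^\gamma f=|\mathbb S^{d-1}|\int_\R h$. Writing $\phi=M_f/W$, Lemma \ref{LK} (i) gives
\begin{equation}\label{prof}
\Lap h(\zeta)=K(\zeta)\,\phi(\sigma+\zeta/\beta).
\end{equation}
Since $E$ is even, \eqref{FE} says that the Fourier transform replaces $\phi(z)$ by $\phi(-z)$.

\section{Lower bounds: proof of Theorem \ref{T1}, first part}

\subsection{Away from the critical exponent}

\begin{proposition}\label{Pmass}
Suppose that $n\ge n_0$ and $b\ge1$. Let $f\in\mathcal A_s(|x|^\gamma;d)$ be radial, with profile normalized by $\|h\|_1=1$. Then $p=\Lap h/K$ satisfies $|p|\le1$ on $-b\le\re\zeta\le0$, and
\begin{equation}\label{inv}
h(y)=\frac1{2\pi i}\int_{\re\zeta=-1}K(\zeta)p(\zeta)e^{-\zeta y}\dd\zeta,\qquad|h(y)|\lesssim e^y.
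\end{equation}
Moreover $\log r(f)\ge u_*-C\beta$, with $C$ universal.
\end{proposition}

\begin{proof}
As $f$ is bounded and $|x|^\gamma f\in L^1$, the function $M_f$ is holomorphic for $-\lambda<\re z<\sigma$, and it is bounded and continuous for $0\le\re z\le\sigma$. Near the imaginary axis $\phi(-z)=s\phi(z)$. So $\phi$ extends by this symmetry to a continuous function on $|\re z|\le\sigma$, holomorphic inside.

On the two boundary lines $|\phi|\le1$, by \eqref{prof}. For $0\le\eta\le\sigma$ we have $|W(\sigma-\eta+it)|=W(\sigma-\eta)e^{-D_\eta(t)}$ and $D_\eta(t)\le\frac12\Psi''(\sigma)t^2$. Hence $\phi$ grows at most like $e^{O(t^2)}$, and the Phragm\'en--Lindel\"of principle gives $|\phi|\le1$ in the strip. Now \eqref{inv} follows from Fourier inversion and Lemma \ref{LK} (iv).

Since $\int h\le0$, the negative part of $h$ has mass at least $\frac12$. It is supported in $y\le y_0=(\log r(f)-u_*)/\beta$. Therefore $e^{y_0}\gtrsim1$.
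\end{proof}

\subsection{A summation formula}
The next bound is valid however small $\sigma$ is. Put $u_0=\frac12\log\frac\lambda{2\pi}$.

\begin{proposition}\label{Pcert}
In all cases, $\log\A_s(|x|^\gamma;d)\ge u_0-C\lambda^{-2/3}$, with $C$ universal.
\end{proposition}

\begin{proof}
\emph{Step 1: the kernel.} In terms of $g$, the Fourier transform is $g\mapsto\int g(v)k(\cdot+v)\dd v$, where $k(u)=2\pi e^uJ_{\lambda-1}(2\pi e^u)$. The bound $|J_\nu(t)|\le(t/2)^\nu/\Gamma(\nu+1)$, valid for $\nu\ge-\frac12$, gives
\begin{equation}\label{k0}
|k(u)|\le2\pi^\lambda e^{\lambda u}/\Gamma(\lambda).
\end{equation}
We claim that there is $\eta\simeq\lambda^{2/3}$, with $\eta\le\lambda$, such that for all real $u$
\begin{equation}\label{k1}
|k(u)|\lesssim\eta\,e^{\eta(u-2u_0)},\qquad0\le\int_{-\infty}^uk\lesssim1 .
\end{equation}
For $\lambda<n_0$, the first bound follows from \eqref{k0} with $\eta=\lambda$. For $\lambda\ge n_0$, take $W,K,\beta,u_*$ for the parameter $\sigma=0$, and set $\eta=1/\beta$. Weber's integral gives, for $\frac12<\re z<\lambda$,
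\[
\Lap k(-z)=\frac{G(-z)}{G(z)}=\frac{W(-z)}{W(z)}=e^{-2u_*z}K(-\beta z)^2 .
\]
Invert this on $\re z=\eta$, using Lemma \ref{LK} (iv) and $u_*=u_0+O(1/\lambda)$. The first bound follows.

For the second we use Cooke's theorem \cite{Co}: for $\nu>-1$, the areas of the successive arches of $J_\nu$ on $(0,\infty)$ decrease. Thus $\int_0^tJ_\nu$ is non-negative, and is largest at the first positive zero of $J_\nu$. For $\nu=\lambda-1$ this zero is at most $\lambda+O(\lambda^{1/3})$, which corresponds to $u\le2u_0+O(1/\eta)$. The first bound in \eqref{k1} now gives the second.

\smallskip
\emph{Step 2: rescaling.} Let $f\in\mathcal A_s(|x|^\gamma;d)$ be radial, and let $e^{u_1}>r(f)$. We show that $\eps=e^{2\eta(u_1-u_0)}$ cannot be smaller than a universal constant, which proves the proposition. Put
\[
\tilde g(y)=g(u_1+y/\eta),\qquad\tilde k(y)=\eta^{-1}k(2u_1+y/\eta),\qquad S(y)=\int_{-\infty}^y\tilde k,
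\]
and $Tv(y)=\int v(y')\tilde k(y+y')\dd y'$. Then $T\tilde g=s\tilde g$, $\ \tilde g\ge0$ on $[0,\infty)$, and
\[
|\tilde k(y)|\lesssim\eps e^y,\qquad0\le S(y)\lesssim\min\{1,\eps e^y\}.
\]
With $\alpha=\sigma/\eta$, define
\[
w(y)=\begin{cases}
\cosh\alpha y&\text{if }\alpha\le\frac12\text{ and }s=+1\quad\text{(case A)},\\
\alpha^{-1}\sinh(\alpha(y+1))&\text{if }\alpha\le\frac12\text{ and }s=-1\quad\text{(case B)},\\
e^{\alpha y}&\text{if }\alpha>\frac12\quad\text{(case C)}.
\end{cases}
\]
In each case $\int\tilde gw\le0$. Indeed $M_f(\sigma)\le0$, and in cases A and B we have $\sigma<\lambda$, so that $sM_f(-\sigma)\le0$ by \eqref{FE}. Also $w\ge1$ on $[0,\infty)$, and $w(0)+\int_{-\infty}^0|w'|e^y\dd y\lesssim1$.

\smallskip
\emph{Step 3: the formula.} Define functions on $(-\infty,0]$, extended by zero to $\R$, by $v_0=w$ and $v_{j+1}=sTv_j$. Integration by parts gives, for all real $y$,
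\begin{equation}\label{parts}
Tv_j(y)=v_j(0)S(y)-\int_{-\infty}^0v_j'(y')S(y+y')\dd y' .
\end{equation}
From \eqref{parts} and its derivative we get by induction that $|v_j(y)|+|v_j'(y)|\le(C\eps)^je^y$ for $j\ge1$ and $y\le0$. Using \eqref{parts} again, now with $S\lesssim1$, we find $\sup_\R|Tv_j|\lesssim(C\eps)^j$ for $j\ge1$.

For small $\eps$ we may therefore put $v=\sum_{j\ge0}v_j$ and
\[
\mu=w-v+sTv .
\]
Then $\mu=0$ on $(-\infty,0]$, while $\mu=w+sTv_0+O(\eps)$ on $(0,\infty)$. In case A we have $w'\le0$ on the negative axis, so $sTv_0\ge0$ by \eqref{parts}. In case B we have $w'\ge0$, and in case C we have $\int_{-\infty}^0|w'|=1$. In both of these cases \eqref{parts} gives, for $y>0$ and $\eps\le1/e$,
\[
-sTv_0(y)\lesssim\min\{1,\eps e^y\}\le\frac{1+y}{\log(1/\eps)}\le\frac{2w(y)}{\log(1/\eps)}.
\]
So $\mu>0$ on $(0,\infty)$ if $\eps$ is small enough.

By \eqref{k0}, $f\in L^1$ and $\eta\le\lambda$, Fubini's theorem applies and gives $\int\tilde g\,Tv=\int v\,T\tilde g=s\int\tilde gv$. Hence
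\[
\int_0^\infty\tilde g\mu=\int_\R\tilde gw\le0 .
\]
This forces $\tilde g=0$ on $(0,\infty)$. Then $f$ has compact support, a contradiction.
\end{proof}

\subsection{Conclusion}
For bounded $n$, the lower bound in Theorem \ref{T1} follows from Proposition \ref{Pcert}, as $\log R(d,\gamma)=O(1)$. Let $n$ be large. If $b\ge1$, use Proposition \ref{Pmass} and Lemma \ref{LK} (ii). If $b<1$, then $\theta\lesssim n^{-1/3}$. In that case $\lambda\simeq n$ and $\log R(d,\gamma)=u_0+O(n^{-2/3})$, and Proposition \ref{Pcert} applies.

\section{Upper bounds: proof of Theorem \ref{T1}, second part}

\subsection{Generating functions with a given profile}\label{SecGen}
Let $p_1,p_2$ be continuous on $\re\zeta\le0$, holomorphic inside, real on the negative axis, and $O((1+|\zeta|)^{-2})$. Put
\begin{equation}\label{gen}
\phi(z)=p_1(\beta(z-\sigma))+p_2(\beta(-z-\sigma)),\qquad g(u)=\frac1{2\pi i}\int_{\re z=c}W(z)\phi(z)e^{-zu}\dd z .
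\end{equation}
By \eqref{D} and Cauchy's theorem, $g$ does not depend on $c\in[-\sigma,\sigma]\cap(-\lambda,\infty)$. It is real and continuous, and taking $c=0$ shows that $g\in L^2(\R)$.

We say that the corresponding radial function $f\in L^2(\R^d)$ is \emph{generated by} $(p_1,p_2)$. By \eqref{FE}, $\widehat f$ is generated by $(p_2,p_1)$. Taking $c=\sigma$, we see that the profile of $f$ is given by Fourier inversion from
\begin{equation}\label{genprof}
\Lap h(i\tau)=K(i\tau)\big(p_1(i\tau)+p_2(-2b-i\tau)\big).
\end{equation}
Such an $f$ need not be integrable, but the next lemma removes this difficulty.

\begin{lemma}\label{Lreg}
Let $f\in L^2(\R^d)$ be real, radial and continuous away from the origin, with $\widehat f=sf$. Suppose that $|x|^\gamma f\in L^1$, that $\int|x|^\gamma f<0$, and that $f(x)>0$ for $|x|\ge r$. Then $\A_s(|x|^\gamma;d)\le r$.
\end{lemma}

\begin{proof}
For $0<\eps\le\frac12$ let
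\[
\mathcal M_\eps f(x)=e^{-\pi\eps|x|^2}\,\eps^{-d/2}\int_{\R^d}f(y)\,e^{-\pi|y-x'|^2/\eps}\dd y,\qquad x'=\sqrt{1-\eps^2}\,x .
\]
This is a multiple of Mehler's operator. It has a symmetric kernel, maps $L^2$ to $\Sch$, and commutes with the Fourier transform.

The functions $\mathcal M_\eps(|\cdot|^\gamma)$ tend to $|x|^\gamma$ away from the origin as $\eps\to0$. They are dominated by a multiple of $|x|^\gamma$ if $\gamma\le0$, and of $1+|x|^\gamma$ if $\gamma>0$. Hence $\int|x|^\gamma\mathcal M_\eps f\to\int|x|^\gamma f<0$.

Fix $\delta>0$ and let $|x'|\ge r+2\delta$. The contribution of $B_r$ to the integral defining $\mathcal M_\eps f(x)$ is at most $\|f\|_{L^1(B_r)}e^{-\pi(|x'|-r)^2/\eps}$ in modulus. The ball of radius $\delta/2$ about $(r+\frac32\delta)x'/|x'|$ contributes at least $c\,e^{-\pi(|x'|-r-\delta)^2/\eps}$, where $c=c(f,\delta)>0$. The rest is non-negative. So, for small $\eps$, we have $\mathcal M_\eps f\in\mathcal A_s(|x|^\gamma;d)$ and $r(\mathcal M_\eps f)\le r+3\delta$.
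\end{proof}

\subsection{A uniform construction}
Fix $\psi\in C_c^\infty(1,2)$ with $\psi\ge0$ and $\int\psi=1$. Let
\[
\nu=y^{-3}\mathbf 1_{\{y\ge1\}}\dd y-5\delta_1,\qquad p=\Lap\nu\cdot\Lap\psi,
\]
where $\delta_1$ is the unit mass at $1$. Let $f$ be generated by $(p,sp)$, so that $\widehat f=sf$. By \eqref{genprof},
\[
h=\nu*\chi+s\,\nu_b*\chi_b .
\]
Here $\nu_b$ is the reflection of $e^{-2by}\nu$ in the origin, $\Lap\chi(i\tau)=K(i\tau)\Lap\psi(i\tau)$, and $\Lap\chi_b(i\tau)=K(i\tau)\Lap\psi(-2b-i\tau)$.

By Lemma \ref{LK} (iii), $\chi$ and $\chi_b$ lie in a bounded subset of $\Sch$ that does not depend on $d$ or $\gamma$, and $\int\chi=1$. The measure $\nu_b$ has bounded total variation and is supported on the negative axis. Hence $h\in L^1$ and $h(y)=y^{-3}+O(y^{-4})$ for $y\ge1$, with a universal constant. So $h>0$ on $[C,\infty)$.

Let $\omega(t)=1+se^{-2bt}$. Then $\omega(1)>0$, since $b>0$ when $s=-1$. For either sign, $\frac12\le\omega(t)/\omega(1)\le t$ when $t\ge1$. Therefore
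\[
\int_\R h=\iint\omega(y+y')\,\psi(y')\dd y'\dd\nu(y)\le\omega(1)\left(\int_1^\infty\frac{y+2}{y^3}\dd y-\frac52\right)<0 .
\]
Lemma \ref{Lreg} gives $\log\A_s(|x|^\gamma;d)\le u_*+C\beta$. In view of Lemma \ref{LK} (ii), Theorem \ref{T1} is proved.

\section{An extremal problem for the Airy transform}

When $b\to\infty$, the kernel $K$ tends to $e^{-\zeta^3/3}$ and the strip in Proposition \ref{Pmass} becomes a half-plane. Accordingly, let $\mathcal E$ be the space of continuous $h:\R\to\R$ such that $he^{\xi y}\in L^1(\R)$ for every $\xi\le0$ and
\[
p_h(\zeta):=e^{\zeta^3/3}\Lap h(\zeta)\quad\text{is bounded on }\re\zeta\le0 .
\]
Note that
\begin{equation}\label{gauss}
|e^{-\zeta^3/3}|=e^{\xi^3/3-\xi\tau^2}\qquad\text{for }\zeta=-\xi+i\tau .
\end{equation}
By inversion on $\re\zeta=-1$, every $h\in\mathcal E$ is real analytic.

For $\psi\in C_c^\infty(0,\infty)$ let $\psi^{\Ai}(y)=\int\Ai(t-y)\psi(t)\dd t$. This is a Schwartz function, with $\Lap\psi^{\Ai}(i\tau)=e^{-(i\tau)^3/3}\Lap\psi(i\tau)$. Put
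\[
y_k=2^{2/3}|a_k|,\qquad\omega_k=2^{2/3}\Ai'(a_k)^{-2}.
\]
Both $\omega_k$ and $y_{k+1}-y_k$ are comparable to $y_k^{-1/2}$. So $\sum\omega_k\delta_{y_k}$ gives uniformly bounded mass to intervals of length one.

\subsection{Quadrature}

\begin{lemma}\label{Lquad}
If $h\in\mathcal E$ and $\psi\in C_c^\infty(0,\infty)$ has integral $1$, then
\[
\int_\R h=\sum_{k\ge1}\omega_k\,(h*\psi*\psi)(y_k).
\]
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{quad0}
\sum_{k\ge1}\omega_k\,\psi^{\Ai}(y_k)=1 .
\end{equation}
Consider the entire function $F(z)=\psi^{\Ai}(-2^{2/3}z)$. With the principal branch, $|\Ai(w)|\lesssim e^{-\frac23\re w^{3/2}}$ for $|\arg w|\le\pi$, and $\re(w+t)^{3/2}$ is non-decreasing in the real variable $t$. Airy's equation gives
\[
w^2\int\Ai(t+w)\psi(t)\dd t=\int\Ai(t+w)\,(\partial_t^2-t)^2\psi(t)\dd t .
\]
Taking $w=2^{2/3}z$, we obtain $|F(z)|\le C_\psi|z|^{-2}e^{-\frac43\re z^{3/2}}$.

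Now consider large circles $|z|=\rho$ with $\frac43\rho^{3/2}\in\frac\pi2+2\pi\mathbb N$. These cross the negative axis near the extrema of $\Ai$, and on them the standard asymptotic expansions give $|\Ai(z)|\gtrsim\rho^{-1/4}e^{-\frac23\re z^{3/2}}$. Since $|\Ai(z)\pm i\Bi(z)|=2|\Ai(e^{\mp2\pi i/3}z)|$, the same expansions give
\[
\Big|\frac{\Bi(z)}{\Ai(z)}\mp i\Big|\lesssim e^{\frac43\re z^{3/2}}\qquad\text{for }|z|=\rho,\ \pm\operatorname{Im}z\ge0 .
\]
Therefore
\[
\oint_{|z|=\rho}F\,\frac{\Bi}{\Ai}\dd z=-2i\int_{-\rho}^\rho F+O(1/\rho).
\]
By the Wronskian relation, $\Bi/\Ai$ has residue $-1/(\pi\Ai'(a_k)^2)$ at $a_k$. Letting $\rho\to\infty$ gives $\sum F(a_k)\Ai'(a_k)^{-2}=\int_\R F=2^{-2/3}$, which is \eqref{quad0}.

Define $q$ by $\Lap q(i\tau)=p_h(i\tau)\Lap\psi(i\tau)$. It is the convolution of $h$ with a Schwartz function, so $q\in L^1$, and $\int q=\int h$. Moving the line of inversion to the left shows that $q$ vanishes on the negative axis. Also $h*\psi*\psi=q*\psi^{\Ai}$. Apply \eqref{quad0} to $\psi(\cdot-t)$ for $t\ge0$, and integrate against $q(t)\dd t$. Fubini's theorem applies because $\sum\omega_k|\psi^{\Ai}(y_k-t)|$ is bounded in $t$.
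\end{proof}

\subsection{Solution of the problem}
For $j=0,1,2$ let
\[
\varphi_j(y)=\frac{\Ai(-2^{-2/3}y)^2}{(y-y_1)^j}.
\]
These functions are entire, decay faster than any exponential at $-\infty$, and satisfy $|\varphi_j(y)|\lesssim(1+|y|)^{-j-1/2}$ on $\R$.

\begin{proposition}\label{PAiry}\leavevmode
\begin{itemize}
\item[(i)] If $h\in\mathcal E\setminus\{\mathbf 0\}$ satisfies $\int h\le0$ and $h\ge0$ on $(y_0,\infty)$, then $y_0\ge y_1$.
\item[(ii)] The functions $\varphi_1$ and $\varphi_2$ belong to $\mathcal E$, and $\int\varphi_1=0$. In particular, the bound in {\rm(i)} is attained.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Suppose that $y_0<y_1$. Take $\psi\ge0$ with integral $1$, supported in $(0,(y_1-y_0)/2)$. Since $h$ is analytic and non-zero, $(h*\psi*\psi)(y_k)>0$ for every $k$. This contradicts Lemma \ref{Lquad}.

(ii) Airy's equation gives $\varphi_0'''=-y\varphi_0'-\frac12\varphi_0$. Hence $(\Lap\varphi_0)'=-(\zeta^2+\frac1{2\zeta})\Lap\varphi_0$ for $\re\zeta<0$, that is, $p_{\varphi_0}(\zeta)=c\,(-\zeta)^{-1/2}$. For $j=1,2$ we have
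\[
\big(e^{-y_1\zeta}\Lap\varphi_j\big)'=e^{-y_1\zeta}\Lap\varphi_{j-1}.
\]
Integrate this vertically from $\zeta=-\xi+i\tau$ to infinity, away from the real axis. The term at infinity vanishes by the Riemann--Lebesgue lemma. By \eqref{gauss},
\[
|p_{\varphi_j}(\zeta)|\le\sup_{\re\zeta'=-\xi}|p_{\varphi_{j-1}}(\zeta')|\int_{|\tau|}^\infty e^{-\xi(t^2-\tau^2)}\dd t\le\xi^{-1/2}\sup_{\re\zeta'=-\xi}|p_{\varphi_{j-1}}(\zeta')| .
\]
So $p_{\varphi_1}$ and $p_{\varphi_2}$ are bounded for $\re\zeta\le-1$. They are bounded on the imaginary axis since $\varphi_1,\varphi_2\in L^1$, and they are $O(e^{\tau^2})$ in the strip between. The Phragm\'en--Lindel\"of principle shows that $\varphi_1,\varphi_2\in\mathcal E$.

Finally, apply Lemma \ref{Lquad} to $\varphi_1$, and let $\psi\ge0$ concentrate at $0$. We have $\varphi_1(y_k)=0$ for all $k$, and $\sum\omega_ky_k^{-3/2}<\infty$. Dominated convergence gives $\int\varphi_1=0$.
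\end{proof}

\section{The second term: proof of Theorem \ref{T2}}

The hypothesis says that $b\to\infty$, which forces $n\to\infty$. By Lemma \ref{LK} (ii), we must show that
\begin{equation}\label{goal}
\log\A_s(|x|^\gamma;d)=u_*+\beta\,(y_1+o(1)).
\end{equation}

\subsection{Lower bound}
Suppose that the lower bound in \eqref{goal} fails. Then there are $y_0<y_1$, a sequence of parameters with $b\to\infty$, and radial functions in the corresponding classes, whose profiles satisfy
\[
\|h^{(j)}\|_1=1,\qquad\int h^{(j)}\le0,\qquad h^{(j)}\ge0\text{ on }(y_0,\infty).
\]
By Proposition \ref{Pmass} and Montel's theorem, a subsequence of the functions $p^{(j)}$ converges locally uniformly on $\re\zeta<0$ to some $p$ with $|p|\le1$. By \eqref{inv}, Lemma \ref{LK} (iii), (iv) and dominated convergence, $h^{(j)}$ converges pointwise to
\[
h(y)=\frac1{2\pi i}\int_{\re\zeta=-1}e^{-\zeta^3/3}p(\zeta)e^{-\zeta y}\dd\zeta .
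\]
By \eqref{gauss}, the line can be moved anywhere in $\re\zeta<0$. Also $h\in L^1$ by Fatou's lemma. Hence $h\in\mathcal E$, with $p_h=p$.

The bound $|h^{(j)}(y)|\lesssim e^y$ gives convergence in $L^1(-\infty,y_0)$. So the negative part of $h$ has mass at least $\frac12$, and $h\ne\mathbf 0$. On $(y_0,\infty)$ we have $h\ge0$, and Fatou's lemma there gives $\int_\R h\le0$. This contradicts Proposition \ref{PAiry} (i).

\subsection{Upper bound}\label{SecUp}
Fix $\eps>0$, and $\psi\in C_c^\infty(0,\eps)$ with $\psi\ge0$ and $\int\psi=1$. For $\delta>0$ and $j=1,2$ put
\[
Q_j=\big(p_{\varphi_j}+(-1)^j\delta\big)\Lap\psi,\qquad h_j=\varphi_j*\psi+(-1)^j\delta\,\psi^{\Ai}.
\]
(The index $j=2$ is needed only in \S\ref{SecLP}.) The asymptotics of $\Ai$ on the negative axis show that $(\varphi_j*\psi)(y)\simeq y^{-j-1/2}$ for large $y$, because the rapid oscillation averages out. Moreover $\varphi_1*\psi>0$ on $[y_1+\eps,\infty)$, $\ \varphi_2*\psi>0$ on $\R$, and $\psi^{\Ai}>0$ on $(-\infty,0]$. We can therefore fix $\delta$ so small that, for some $c>0$,
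\begin{equation}\label{pos}
h_1(y)\ge c\,y^{-3/2}\quad(y\ge y_1+\eps),\qquad h_2(y)\ge c\,(1+y)^{-5/2}\quad(y\ge0),\qquad h_2>0\text{ on }\R .
\end{equation}
Note that $\int h_1=-\delta$.

\begin{lemma}\label{Lconv}
Let $j,j'\in\{1,2\}$, and let $h$ be the profile of the function generated by $(Q_j,\pm Q_{j'})$. As $b\to\infty$,
\[
\sup_{y\in\R}\,(1+|y|)^{j+1/2}\,|h(y)-h_j(y)|\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{genprof}, $h=\varphi_j*\chi_1+(-1)^j\delta\chi_2\pm\chi_3$, where $\Lap\chi_1$, $\Lap\chi_2$, $\Lap\chi_3$ are given at $i\tau$ by
\[
e^{(i\tau)^3/3}K(i\tau)\Lap\psi(i\tau),\qquad K(i\tau)\Lap\psi(i\tau),\qquad K(i\tau)Q_{j'}(-2b-i\tau).
\]
By Lemma \ref{LK} (iii), $\chi_1\to\psi$ and $\chi_2\to\psi^{\Ai}$ in $\Sch$. We have $Q_{j'}(\zeta)=O((1+|\zeta|)^{-N})$ on $\re\zeta\le0$ for every $N$, so Cauchy's estimates show that $\chi_3\to0$ in $\Sch$. The claim follows from $|\varphi_j(y)|\lesssim(1+|y|)^{-j-1/2}$.
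\end{proof}

Let $f$ be generated by $(Q_1,sQ_1)$, so that $\widehat f=sf$. By Lemma \ref{Lconv} and \eqref{pos}, for large $b$ its profile is integrable, has negative integral, and is positive on $[y_1+\eps,\infty)$. Lemma \ref{Lreg} gives $\log\A_s(|x|^\gamma;d)\le u_*+\beta(y_1+\eps)$. This proves \eqref{goal} and Theorem \ref{T2}.

\section{The linear programming bound: proof of Theorem \ref{T3}}\label{SecLP}

Here $\gamma=0$, so $n=2\sigma=d$ and $e^{u_*}=\frac{\sqrt d}\pi(1+O(1/d))$. The expansion of $\A_{\pm1}(d)$ is a case of Theorem \ref{T2}, and the last assertion of Theorem \ref{T3} follows from the first by Stirling's formula. Since $\A_{-1}(d)\le\A_{LP}(d)$, it remains to bound $\A_{LP}(d)$ from above.

Keep $\eps,\psi,\delta$ fixed as in \S\ref{SecUp}, and let $F$ be generated by $(-Q_1,Q_2)$. Then $\widehat F$ is generated by $(Q_2,-Q_1)$. By Lemma \ref{Lconv}, the profiles of $F$ and $\widehat F$ tend to $-h_1$ and $h_2$. So both functions are integrable, and hence continuous. For large $d$ we have $r(-F)\le e^{u_*+\beta(y_1+\eps)}$ and $F(0),\widehat F(0)>0$, and $\widehat F(0)/F(0)\to\delta/\int h_2>0$.

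The function $F(ax)/F(0)$, with $a^d=\widehat F(0)/F(0)$, is correctly normalized, and $a=1+O(1/d)=1+o(\beta)$. As $\eps$ is arbitrary, it suffices to prove that
\[
\widehat F\ge0\qquad\text{for all large }d .
\]
Suppose instead that $\widehat F$ is negative at a radius $\rho=\rho_d>0$, along a sequence $d\to\infty$. Put $u=\log\rho$ and $y=(u-u_*)/\beta$. After passing to a subsequence, one of the following three cases occurs.

\subsection{The case of $y$ bounded below}
This contradicts Lemma \ref{Lconv} and \eqref{pos}.

\subsection{The case of bounded $\rho$}
Let $j_d(t)$ be the mean of $\cos(t\omega_1)$ over $\omega\in\mathbb S^{d-1}$. Then $|j_d|\le1$, and $j_d(t\sqrt d)\to e^{-t^2/2}$ locally uniformly. The profile $h$ of $F$ tends to $-h_1$ in $L^1$, so
\[
\frac{\widehat F(\rho)}{|\mathbb S^{d-1}|}=\int_\R h(t)\,j_d\big(2\pi\rho\,e^{u_*+\beta t}\big)\dd t=\delta e^{-2\rho^2}+o(1).
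\]
This is positive for large $d$, a contradiction.

\subsection{The case $\rho\to\infty$ and $y\to-\infty$}
The function $\Psi'$ increases from $0$ to $\infty$ on $[0,n)$. Choose $\eta\in(0,n)$ with $\Psi'(\eta)=u_*-u$, and put $q=n-\eta$.

We claim that $\beta\eta\to\infty$ and $q\to\infty$. The first claim holds because $\Psi'(\eta)/\beta=-y\to\infty$, whereas $\Psi'(L/\beta)/\beta\to L^2$ for fixed $L$ by Lemma \ref{LK} (iii). For the second, suppose that $q\le L$ along a subsequence. Using $1+\tanh(na/2)\ge2(1-e^{-\eta a})$, we get
\[
\Psi'(\eta)\ge\int_{1/n}^1e^{-qa}(1-e^{-\eta a})^3\,\frac{\mathrm da}{2a}\ge\frac12\log n-C_L .
\]
Then $u$ is bounded above, contrary to assumption.

Let $\phi$ be the function in \eqref{gen} for the pair $(Q_2,-Q_1)$, and take $c=\sigma-\eta$. We have
\[
\phi(c+it)=Q_2(-\beta\eta+i\beta t)-Q_1(-\beta q-i\beta t).
\]
For $\xi\le0$ we have $p_{\varphi_2}(\xi)\ge0$. Also $p_{\varphi_1}(\xi)\le0$, because $\Lap\varphi_1(\xi)=\int\varphi_1(t)(e^{\xi t}-e^{\xi y_1})\dd t$. Hence $(-1)^jQ_j(\xi)\ge\delta\Lap\psi(\xi)>0$, and $\phi(c)>0$.

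The ratios $Q_j(\xi+i\tau)/Q_j(\xi)$ are bounded, and they tend to $1$ as $\tau\to0$, uniformly in $\xi\le0$. For the factor $\Lap\psi$ this holds because $\psi\ge0$ has compact support. For the other factor it holds because $p_{\varphi_j}$ is bounded and continuous, with bounded derivative on $\re\zeta\le-1$. It follows that $\phi(c+it)/\phi(c)$ is bounded, and tends to $1$ whenever $\beta t\to0$.

Put $V=\Psi''(\eta)$. By \eqref{gen} and Lemma \ref{LK} (i), $\widehat F(\rho)$ is a positive multiple of
\begin{equation}\label{saddle}
\int_\R\exp\big(\Psi(\eta-it)-\Psi(\eta)+it\Psi'(\eta)\big)\,\frac{\phi(c+it)}{\phi(c)}\dd v,\qquad\text{where }t=\frac v{\sqrt V}.
\end{equation}
Let $\varrho=\min\{\eta,q\}$, which tends to infinity. From
\[
\varrho\,a\,e^{-3qa}\le e^{-na}\sinh\eta a\le e^{-qa}\min\{1,\eta a\}
\]
and \eqref{mb}, we obtain
\[
V\simeq\frac\varrho{q^2},\qquad D_\eta(t)\ge\frac\varrho4\log\Big(1+\frac{t^2}{9q^2}\Big),\qquad|\Psi'''(\eta-it)|\lesssim\frac1{q^2}.
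\]
By Bernoulli's inequality, the integrand in \eqref{saddle} is $O((1+v^2)^{-1})$. By Taylor's formula, the exponent is $-v^2/2+O(|v|^3q\varrho^{-3/2})$. Since $\eta/n^{2/3}\to\infty$ and $q\to\infty$,
\[
q\varrho^{-3/2}\le q^{-1/2}+n\eta^{-3/2}\to0,\qquad\frac\beta{\sqrt V}\lesssim\beta\sqrt n+\frac{\beta n}{\sqrt\eta}\to0 .
\]
By dominated convergence, \eqref{saddle} tends to $\sqrt{2\pi}$. So $\widehat F(\rho)>0$ for large $d$, a contradiction. This completes the proof of Theorem \ref{T3}.

\section{Polynomial weights: proof of Theorem \ref{T4}}

Choose a closed ball $U\not\ni0$ on which the homogeneous part of $P$ of top degree has no zeros. Then $|P(a\xi)|\gtrsim1$ for $\xi\in U$ and all real $a$ with $|a|$ large. Take $\varphi\in C_c^\infty(U)$ with $\varphi\ge0$ and $\int\varphi=1$, and put $\varphi_a(\xi)=|a|^{-d}\varphi(\xi/a)$.

Let $\chi(t)=\sum_{k\ne0}c_ke^{2\pi ikt}$ be a smooth, real, even function of mean zero, with $\chi\le1$ everywhere and $\chi=1$ near $0$. For $t>0$ define
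\[
X_t(x)=\int_{\R^d}\chi(t\,x\cdot\xi)\,\varphi(\xi)\dd\xi=\sum_{k\ne0}c_k\,\widehat{\varphi_{kt}}(x).
\]
Then $X_t\le1$ everywhere, $X_t=1$ on $B_{c/t}$ for some $c>0$, and $X_t(x)=X_1(tx)\to0$ as $t|x|\to\infty$.

Write $D=\nabla/(2\pi i)$. For large $t$ define
\[
Y_t=si^{\rr}\sum_{k\ne0}c_k\,\frac{P(D)\varphi_{kt}}{P},
\]
where the $k$-th term is taken to be zero outside $ktU$. The function $Y_t$ is real, by the parity of $P$. It satisfies $|Y_t|\lesssim t^{-d}$, and it vanishes on $B_{c't}$ for some $c'>0$. Fix $t$ so large that $\mu=1-X_t+Y_t$ is at least $\frac12$ outside $B_{c't}$. Then $\mu$ is bounded and non-negative, and it vanishes on $B_{c/t}$.

Let $f\in\mathcal A_s(P;d)$. Since $P\,\widehat{\varphi_a}$ is the Fourier transform of $P(D)\varphi_a$, we have
\[
\int Pf\,\widehat{\varphi_a}=si^\rr\int f\,P(D)\varphi_a .
\]
Summing over $a=kt$ gives $\int PfX_t=\int PfY_t$. Hence $\int Pf\mu=\int Pf\le0$. If $r(Pf)<c/t$, this forces $Pf=0$ outside $B_{c't}$. Then $f$ has compact support, a contradiction. So $\A_s(P;d)\ge c/t$.

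\section{Dimension shifts: proof of Theorem \ref{T5}}

The inequality $\A_{s'}(\widetilde P;d)\le\A_s(P;d+2\ell)$ is part of \cite[Theorem 4]{CQ}. For the reverse inequality, let $f\in\mathcal A_{s'}(\widetilde P;d)$. Then $f\in L^2$ and $\widehat f=s(-i)^\ell f$. Define
\[
f_0(\rho)=\rho^{-\ell}\int_{\mathbb S^{d-1}}f(\rho\omega)H(\omega)\dd\omega\quad(\rho>0),\qquad f^\sharp(y)=f_0(|y|)\quad(y\in\R^{d+2\ell}\setminus\{0\}).
\]
Up to a positive constant, $H(x)f_0(|x|)$ is the orthogonal projection of $f$ onto the subspace of $L^2(\R^d)$ consisting of the products of $H$ with radial functions.

We use Bochner's relation \cite[Chapter III, Theorem 4 and its corollary]{St}. It states that the Fourier transform of $H(x)v(|x|)\in L^2(\R^d)$ is $(-i)^\ell H(\xi)\tilde v(|\xi|)$, where $\tilde v$ is the radial Fourier transform of $v$ in dimension $d+2\ell$. In particular, the Fourier transform maps this subspace onto itself and commutes with the projection. Hence $f^\sharp\in L^2(\R^{d+2\ell})$ and $\widehat{f^\sharp}=sf^\sharp$. Moreover,
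\begin{equation}\label{shift}
\rho^{2\ell}P_0(\rho)f_0(\rho)=\int_{\mathbb S^{d-1}}(\widetilde Pf)(\rho\omega)\dd\omega .
\end{equation}
It follows that $Pf^\sharp\in L^1$, that $\int Pf^\sharp\le0$, and that $r(Pf^\sharp)\le r(\widetilde Pf)$.

Since $|P|$ is bounded below outside a ball and $f^\sharp\in L^2$, we get $f^\sharp\in L^1$. Being an integrable eigenfunction, $f^\sharp$ extends continuously to the origin. If $f^\sharp=\mathbf 0$, then \eqref{shift} and the sign condition give $Hf=0$ outside a ball, and so $f=\mathbf 0$, which is excluded. Therefore $f^\sharp\in\mathcal A_s(P;d+2\ell)$, and the proof is complete.

\end{document}
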